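\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\title{Explicit two-sided expanders with square-root loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all degrees $2\le d_1\le d_2$, we construct explicit $(d_1,d_2)$-biregular graphs in which every small linear-sized set $S$ on the side of degree $d_i$ has at least $(d_i-O(\sqrt{d_2}))|S|$ unique-neighbors. The graphs have logarithmic girth and carry a free action of a group of linear size. In particular, degree $O(1/\eps^2)$ suffices for two-sided $(1-\eps)$-lossless expansion. The best previous guarantee, due to Hsieh, Lubotzky, Mohanty, Reiner and Zhang, was $(1-o(1))d_i|S|$.

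The same construction gives explicit $d$-regular graphs whose small subgraphs have average degree $d^{1/3+o(1)}$. This is below the spectral barrier of $\sqrt d$, and answers a question of those authors.

Our graphs are lifts of a complete bipartite graph by matrix groups over a twisted polynomial ring. The analysis uses no eigenvalues. We realize the vertices as points and lines on a variety of bounded dimension, and apply the polynomial method with multiplicities on that variety.
\end{abstract}

\section{Introduction}

A \emph{unique-neighbor} of a vertex set $S$ is a vertex adjacent to exactly one member of $S$. In a random $d$-regular bipartite graph, all small sets on either side have $(d-O(1))|S|$ unique-neighbors. Matching this by an explicit construction is a basic problem in pseudorandomness. Its two-sided form is also what the quantum codes of Lin and Hsieh \cite{LH22} require.

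Hsieh, McKenzie, Mohanty and Paredes \cite{HMMP24} constructed two-sided expanders of any constant imbalance with $\gamma d|S|$ unique-neighbors, for a small constant $\gamma$. Building on their graph product, Hsieh, Lubotzky, Mohanty, Reiner and Zhang \cite{HLMRZ25} reached $\gamma=1-\eps$ for every $\eps>0$ and all sufficiently large degrees. In this work we reduce the loss from $\eps d$ to $O(\sqrt d)$, by a different method.

\subsection{Our results}

\begin{definition}
A family of bipartite graphs $Z$ is \emph{algebraic} if each member has a group of $\Omega(|V(Z)|)$ automorphisms that preserves the two sides and acts freely on the vertices. It is \emph{explicit} if its members can be output deterministically in time polynomial in their size. The degrees are treated as constants in both notions.
\end{definition}

\begin{theorem}[Square-root loss; see Theorem~\ref{thm:vertex}]\label{thm:main}
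There is an absolute constant $C$ such that, for all integers $2\le d_1\le d_2$, there is an explicit algebraic infinite family of $(d_1,d_2)$-biregular graphs $Z$ in which:
\begin{enumerate}
\item every $S\subseteq L(Z)$ with $|S|\le d_2^{-C}|V(Z)|$ has at least $(d_1-C\sqrt{d_2})|S|$ unique-neighbors;
\item every $S\subseteq R(Z)$ with $|S|\le d_2^{-C}|V(Z)|$ has at least $(d_2-C\sqrt{d_2})|S|$ unique-neighbors;
\item the girth is at least $C^{-1}\log_{d_2}|V(Z)|$.
\end{enumerate}
\end{theorem}

\begin{remark}
For a fixed aspect ratio, Theorem~\ref{thm:main} gives two-sided $(1-\eps)$-lossless expanders of degree $O(1/\eps^2)$. No rate is stated in \cite{HLMRZ25}; that construction uses cubical complexes of dimension about $1/\eps^2$, and its degree is exponential in the dimension. For \emph{one-sided} expansion, Golowich \cite{Gol23} obtains degree $O(\eps^{-2}\log(1/\eps))$. Our expansion stays lossless on both sides as long as $d_2=o(d_1^2)$.
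\end{remark}

The authors of \cite{HLMRZ25} ask whether explicit graphs can have better small-set \emph{edge} expansion than spectral methods guarantee. A second choice of parameters shows that they can.

\begin{theorem}[Subgraph density below the spectral barrier; see Theorem~\ref{thm:edge}]\label{thm:main2}
There is an absolute constant $C$ such that, for every $d\ge2$, there is an explicit algebraic infinite family of $d$-regular bipartite graphs $Z$ in which every set $S$ of at most $d^{-C}|V(Z)|$ vertices spans at most $Cd^{1/3}(\log d)^8|S|$ edges.
\end{theorem}

Neither theorem reaches the random-graph bound, in which both losses are $O(1)$. The constant $C$ is very large, and we have not tried to reduce it.

\subsection{Context and related work}

\paragraph{The spectral barriers.}
Kahale \cite{Kah95} showed that small sets in a $d$-regular Ramanujan graph expand by a factor of about $d/2$ and induce average degree at most about $1+\sqrt{d-1}$. Eigenvalue bounds alone cannot improve these estimates \cite{Kah95,KK22}. The biregular version of the density bound appears in \cite{HMMP24}.

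\paragraph{Previous constructions.}
Explicit unique-neighbor expanders originate with Alon and Capalbo \cite{AC02}. One-sided lossless expanders were constructed in \cite{CRVW02}, and more simply in \cite{Gol23,CRT23}. The two-sided constructions of \cite{HMMP24,Che24,HLMOZ25,HLMRZ25}, and the recent full-rank variant \cite{AIRT26}, all place copies of a fixed gadget on a large base graph. They therefore have bounded girth. Table~\ref{tab:compare} compares the guarantees.

\begin{table}[ht]
\centering
\caption{Unique-neighbors of small linear-sized sets, for constant aspect ratio.}\label{tab:compare}
\smallskip
\begin{tabular}{lccc}
\hline
Construction & Unique-neighbors of $S$ & Two-sided? & Explicit?\\
\hline
Random graphs & $(d-O(1))|S|$ & yes & no\\
\cite{Gol23} & $(d-O(\sqrt{d\log d}))|S|$ & no & yes\\
\cite{HMMP24} & $\Omega(d)|S|$ & yes & yes\\
\cite{HLMOZ25} & $(1/5-o(1))d|S|$ & yes & yes\\
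\cite{HLMRZ25} & $(1-o(1))d|S|$ & yes & yes\\
\hline
Theorem~\ref{thm:main} & $(d-O(\sqrt d))|S|$ & yes & yes\\
\hline
\end{tabular}
\end{table}

\paragraph{The polynomial method.}
Our argument follows the pattern of Stepanov's method \cite{Ste69} and the method of multiplicities \cite{DKSS13}. Polynomial arguments have given lossless expanders whose degree grows with the number of vertices \cite{GUV09,CGRZ24}. Lewko \cite{Lew26} recently used one to prove the Szemer\'edi--Trotter bound over prime fields.

\paragraph{Sources of the geometry.}
Our variety is a piece of Lang's covering of an algebraic group \cite{Lan56}. Its lines are modeled on Moret-Bailly's rational curves of supersingular abelian surfaces \cite{MB81}, which have degree about $p$ but contain about $p^2$ special points. Maeda \cite{Mae26} recently used such curves for locally recoverable codes. That a subvariety with positive normal bundle has few formal functions, and must stay large in finite covers, is a principle due to Hartshorne \cite{Har68} and Nori \cite{Nor83}. We borrow these ideas, but the proofs below use only elementary algebraic geometry.

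\subsection{Technical overview}

\paragraph{Points and lines.}
Let $q=p^2$. We use a variety $X^\circ$ of fixed dimension that covers an affine space, with a number of sheets comparable to the size of the graph. Right vertices become points of $X^\circ$. Left vertices become lines in $X^\circ$, each passing through $q$ such points. If $S$ is a small constant fraction of the lines, a dimension count gives a nonzero function $f$ that vanishes to high order along all of them.

\paragraph{The square root.}
Expand $f$ around a line with parameter $t$. The part of order $n$ has degree only $O(pn)$ in $t$, although the line has $p^2$ special points. Thus $O(p)$ crossings with other lines of $S$ already constrain $f$. Each crossing makes the low-order terms of $f$ nearly constant in the direction of the crossing line. If these directions are in general position, interpolation spreads this property along the line and to more directions. After four rounds the leading term of $f$ is nearly constant in every direction, which is impossible.

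\paragraph{Two models of one graph.}
When $d\approx q$, general position can fail. At each point there are $d$ crossing lines to choose from, and a given hyperplane contains about a $1/q$ fraction of their directions. We therefore use a group with an automorphism that gives the same graph a second point-line model. A crossing is degenerate in both models with probability only $O(1/q^2)$. A related symmetry exchanges points and lines, which makes the expansion two-sided.

\paragraph{Subgraph density.}
For Theorem~\ref{thm:main2} we take $d\approx p^3$. About $d/q\approx p$ edges at a vertex then share each point of its line. This balances the $O(p)$ crossings needed above.

\subsection{Open questions}

The \emph{ultra-lossless} problem of \cite{HLMRZ25} remains open.

\begin{question}
For every $d\ge3$ and $\eps>0$, are there explicit $d$-regular graphs in which all small linear-sized sets $S$ span at most $(1+\eps)|S|$ edges?
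\end{question}

Our argument stops at $\sqrt d$ because of the factor $p=\sqrt q$ in Lemma~\ref{lem:series}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:construction} defines the graphs. Section~\ref{sec:mult} develops the polynomial method. Sections~\ref{sec:vertex} and~\ref{sec:edge} prove Theorems~\ref{thm:main} and~\ref{thm:main2}. Appendix~\ref{app:random} shows that the constant-sized data in the construction exist.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Throughout, $p\ge16$ is a power of $2$, $q=p^2$, and $\K$ is the algebraic closure of $\F_2$. Logarithms are in base $2$. For a scalar or matrix $Y$, we write $\bar Y$ and $Y^{(q)}$ for the entrywise $p$-th and $q$-th powers. Over $\F_q$ the bar is an involution.

We write $\Mat$ for $24\times24$ matrices, and put $r=24^2$. Such a matrix is a $4\times4$ array of $6\times6$ blocks. The matrix with $Y$ in block $(u,v)$ and zeros elsewhere is $Ye_{uv}$, and $e_{uv}$ means $Ie_{uv}$. The group $\GL_{24}(\F_q)$ acts linearly on $\Mat(\K)$ by
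\[
g*N=\bar gNg^{-1}.
\]
Let $V_{uv}\subseteq\Mat(\K)$ be the space of all $Ye_{uv}$. For $u\in\{2,4\}$ and $v\in\{1,3\}$, the \emph{quadrant} $Q_{uv}$ is the space of matrices supported on block rows $u-1,u$ and block columns $v,v+1$. We call $V_{uv}$ its \emph{corner}. The four quadrants span $\Mat(\K)$. Put
\[
E_1=V_{41},\qquad E_2=V_{41}+V_{43}+V_{21},\qquad E_3=E_2+V_{23},\qquad E_4=\Mat(\K).
\]

\subsection{Flat power series}

Let $f$ be a power series in the entries of a matrix variable $W$, with coefficients in $\K[t]$. We write $f_n$ for its homogeneous part of degree $n$ in $W$, and $\ord f$ for the least $n$ with $f_n\ne0$. For a subspace $B\subseteq\Mat(\K)$, let $\deg_Bf_n$ be the largest degree in $\lambda$ of $f_n(W+\lambda N)$, over $N\in B$.

\begin{definition}[Flatness]
The series $f$ is \emph{$(B,\kappa,\mu)$-flat} if $\deg_Bf_n\le\kappa(n-\mu)$ whenever $f_n\neq0$.
\end{definition}

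Flatness is preserved by shrinking $B$, increasing $\kappa>0$, decreasing $\mu$, or substituting a value for $t$. Considering $f_n(W+\lambda N+\lambda'N')$ shows that
\begin{equation}\label{eq:subadd}
\deg_{B+B'}f_n\le\deg_Bf_n+\deg_{B'}f_n.
\end{equation}

\subsection{General position}

The next definition depends on an integer $k$, fixed in Section~\ref{sec:good}.

\begin{definition}[Forcing]
Consider pairs $(a,B_a)$, where the $a$ are distinct elements of $\F_q$ and the $B_a$ are subspaces of $\Mat(\K)$. They \emph{force} a subspace $E$ if the following holds for every $\kappa\in\{1,2,4,\dots\}$. Whenever $F(\xi)$ is a polynomial of degree at most $k$ whose coefficients are linear functionals on $\Mat(\K)$, and $F(a^{1/\kappa})$ vanishes on $B_a$ for every $a$, all coefficients of $F$ vanish on $E$.
\end{definition}

Forcing is unchanged if one invertible linear map is applied to all the subspaces. Our subspaces are always spanned by matrices over $\F_q$. The conditions on $F$ are then linear equations over $\F_q$, so it suffices to test $F$ defined over $\F_q$.

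\section{Lifts over twisted polynomials}\label{sec:construction}

For a commutative $\F_2$-algebra $R$, let $R\{\tau\}$ be the ring of polynomials $\sum_l\tau^lc_l$ with the rule $c\tau=\tau c^p$. Let $\cA\subseteq\Mat(\F_q\{\tau\})$ be the subring of matrices whose constant term is block upper triangular. Let $\cD$ be the ring of block diagonal matrices over $\F_q$, and $H$ its group of units. For $c\in\F_q$ define
\[
U_1(c)=I+ce_{12},\quad U_2(c)=I+ce_{23},\quad U_3(c)=I+ce_{34},\quad U_4(c)=I+\tau ce_{41}.
\]
Each satisfies $U_l(c)U_l(c')=U_l(c+c')$, so it is its own inverse. Also $U_1$ commutes with $U_3$, and $U_2$ with $U_4$. For $\beta=(b,b')$ put $U(\beta)=U_1(b)U_3(b')$. Let $\Gamma$ be the group generated by $H$ and all the $U_l(c)$. For $m\ge2$, let $\Gamma_m$ be its image in $\cA/\tau^m\cA$.

\begin{definition}[The graphs]
A \emph{labeling} consists of pairs $(a_j,c_j)\in\F_q^2$ for $j\in[d_1]$, pairs $\beta_i=(b_i,b_i')\in\F_q^2$ for $i\in[d_2]$, and elements $h_{ij}\in H$. Set
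\[
g_{ij}=U_4(a_j)U_2(c_j)\,h_{ij}\,U(\beta_i).
\]
The graph $Z_m$ has left side $\Gamma_m\times[d_2]$ and right side $\Gamma_m\times[d_1]$. It joins $(\gamma,i)$ to $(\gamma g_{ij},j)$ for all $\gamma,i,j$.
\end{definition}

The graph $Z_m$ is simple and $(d_1,d_2)$-biregular, and $\Gamma_m$ acts freely on it by left multiplication.

\subsection{Symmetries, size and girth}

Put $\pi=e_{12}+e_{23}+e_{34}+\tau e_{41}$. Then $\pi^4=\tau I$ and $\cA=\bigoplus_{l\ge0}\cD\pi^l$. Conjugation $\theta(g)=\pi g\pi^{-1}$ is an automorphism of $\cA$ that preserves $\tau^m\cA$. It sends $\mathrm{diag}(h_1,h_2,h_3,h_4)$ to $\mathrm{diag}(h_2,h_3,h_4,\bar h_1)$, and
\[
U_1(c)\mapsto U_4(c),\quad U_2(c)\mapsto U_1(c),\quad U_3(c)\mapsto U_2(c),\quad U_4(c)\mapsto U_3(\bar c).
\]
So $\theta$ acts on $\Gamma_m$. It gives two operations on labelings.
\begin{itemize}
\item The \emph{rotation} has labels $\theta^2(g_{ij})$. Its data are $(c_j,\bar a_j)$, $(b_i',\bar b_i)$ and $\theta^2(h_{ij})$. The map $\theta^2$ identifies its graph with $Z_m$.
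\item The \emph{transpose} has labels $\theta(g_{ij}^{-1})$, with the roles of $i$ and $j$ exchanged. Its data are $(b_i,b_i')$, $(c_j,\bar a_j)$ and $\theta(h_{ij}^{-1})$. The map $\theta$ identifies its graph with $Z_m$, with the sides exchanged.
\end{itemize}

\begin{lemma}\label{lem:size}
We have $2^m\le|\Gamma_m|\le q^{rm}$. If each of the lists $(a_j),(c_j),(b_i),(b_i')$ has distinct entries, then $Z_m$ has girth at least $4m$.
\end{lemma}

\begin{proof}
The upper bound is $|\cA/\tau^m\cA|$. For distinct $u,v,w$, the commutator of $I+Pe_{uv}$ and $I+P'e_{vw}$ is $I+PP'e_{uw}$. Hence $\Gamma$ contains $I+e_{13}$ and $I+e_{14}$. If it contains $I+Pe_{13}$, then it contains $I+\tau Pe_{43}$, and then $I+\tau Pe_{13}$. So it contains $I+Pe_{13}$ for all $P\in\F_2[\tau]$, which gives the lower bound.

A cycle of length $n$ gives a product of labels and their inverses that equals $I$ in $\Gamma_m$. After conjugation, this is a product of $n$ factors $h(I+D\pi)$, with $h\in H$ and $D\in\cD$. By distinctness, the matrices $D$ are alternately invertible on blocks $1,3$ and on blocks $2,4$. Moving $\pi$ past an element of $\cD$ shifts its blocks by one. So the coefficient of $\pi^n$ in the product is nonzero, and $n\ge4m$.
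\end{proof}

For a fixed labeling, neighbors in $Z_m$ can thus be computed in time polynomial in $\log|V(Z_m)|$. The group $\Gamma_m$ can be listed by breadth-first search, so the family is explicit.

\subsection{Good labelings}\label{sec:good}

Write $\gamma_0$ for the constant term of $\gamma\in\Gamma_m$. The \emph{direction} of a left vertex $(\gamma,i)$ is the matrix $\gamma_0*e_{41}$. For $h=\mathrm{diag}(h_1,\dots,h_4)\in H$ define
\[
Y(h)=\bar h_4^{-1}h_1,\qquad\text{and put}\qquad T_{ij}(\beta)=U_2(c_j)h_{ij}U(\beta).
\]
The elements $U_2(c)$ act trivially on all four corners. The group $H$ preserves each corner, and $h^{-1}*e_{41}=Y(h)e_{41}$. Suppose that $(\gamma,i)$ and $(\gamma',i')$ have a common neighbor with index $j$. Then $\gamma_0'=\gamma_0T\,h_{i'j}^{-1}U_2(c_j)$, where $T=T_{ij}(\beta_i+\beta_{i'})$. Consequently
\begin{equation}\label{eq:transition}
\gamma_0'*E_s=\gamma_0*(T*E_s),\qquad \gamma_0'*e_{41}=\gamma_0*\bigl(T*Y(h_{i'j})e_{41}\bigr).
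\end{equation}
We also record that
\begin{equation}\label{eq:quadrant}
U(b,b')*Ye_{41}=Ye_{41}+bYe_{42}+\bar b'Ye_{31}+b\bar b'Ye_{32}\in Q_{41}.
\end{equation}

We use two settings of the parameters.
\begin{itemize}
\item In the \emph{vertex setting}, $d_1,d_2\le q$ and $\Lambda=2^{18}$.
\item In the \emph{edge setting}, $d_1=d_2\le p^3$, and $\Lambda$ is the least power of $2$ with $\Lambda\ge2^{18}\log q$.
\end{itemize}
In both settings,
\[
k=2^{18}\Lambda^3p,\qquad\Delta=\Lambda k,\qquad\delta=5p/\Delta,\qquad\Delta'=54\Delta^2/p.
\]

\begin{lemma}[Good labelings exist]\label{lem:good}
There is an absolute constant $p_0$ such that for $p\ge p_0$, in either setting, there is a labeling with the properties below. They hold for the labeling, its transpose, and the rotations of both.
\begin{enumerate}
\item[\textup{(G1)}] Let $i\in[d_2]$ and $s\in\{1,2,3\}$, and let $J$ be a set of $\Delta$ indices $j$ with distinct $a_j$. For any $\beta^{(j)}\in(\F_q^\times)^2$, the pairs $(a_j,\,T_{ij}(\beta^{(j)})*E_s)$, $j\in J$, force $E_{s+1}$.
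\end{enumerate}
In the vertex setting, moreover:
\begin{enumerate}
\item[\textup{(G2)}] Each of the lists $(a_j),(c_j),(b_i),(b_i')$ has distinct entries.
\item[\textup{(G3)}] Let $i\in[d_2]$, let $J$ be a set of $\Delta$ indices $j$, and choose $i_j\ne i$ for each $j\in J$. For at least one of the labeling and its rotation, the following pairs force $E_1$:
\[
\bigl(a_j,\ \K\cdot\bigl(T_{ij}(\beta_i+\beta_{i_j})*Y(h_{i_jj})e_{41}\bigr)\bigr),\qquad j\in J.
\]
\end{enumerate}
In the edge setting, moreover:
\begin{enumerate}
\item[\textup{(G4)}] For every $j$ and any $\Delta$ indices $i$, the matrices $U(\beta_i)*Y(h_{ij})e_{41}$ span $Q_{41}$.
\item[\textup{(G5)}] On any $\Delta'$ indices $j$, either $a_j$ or $c_j$ takes at least $3\Delta$ values.
\end{enumerate}
\end{lemma}

We call such a labeling \emph{good}. The proof is in Appendix~\ref{app:random}. These properties do not involve $m$, so exhaustive search finds a good labeling in time depending only on the degrees.

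\section{Multiplicities along lines}\label{sec:mult}

\subsection{The variety and its lines}

Let $X$ be the variety of pairs $(x,N)$, with $N\in\Mat(\K)$ and $x=I+\sum_{l=1}^{m-1}\tau^lx_l$, such that $x^{(q)}=x(I+\tau N)$ modulo $\tau^m$. Here $x^{(q)}$ is taken coefficientwise. With $x_0=I$, the equations are
\begin{equation}\label{eq:X}
x_l^{(q)}-x_l=\bar x_{l-1}N\qquad(1\le l<m).
\end{equation}
Thus $X$ is obtained from the affine space of matrices $N$ by repeatedly adjoining a root of an equation $z^q-z=c$. It is therefore a finite \'etale cover of that space. We use the following standard properties of such covers.

\begin{fact}\label{fact:etale}
Let $X^\circ$ be a connected component of $X$. Its coordinate ring is a domain, whose rank over $\K[N]$ is the number of points of $X^\circ$ above $N=0$. At each such point $(x,0)$, the system \eqref{eq:X} has a unique solution in $\K[[N]]$ with constant term $x$. Substituting this solution sends every nonzero regular function $f$ on $X^\circ$ to a nonzero series $f^x\in\K[[N]]$.
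\end{fact}

From now on $X^\circ$ is the component containing $(I,0)$. For $\gamma\in\Gamma_m$, put $[\gamma]=\gamma\gamma_0^{-1}$, taken modulo $\tau^m$. Then $([\gamma],0)\in X$, and $(x,N)\mapsto([\gamma]x,N)$ is an automorphism of $X$ that is affine-linear in the $x_l$.

Let $\ell=(\gamma,i)$ be a left vertex, with direction $A=\gamma_0*e_{41}$. We have $\bar AA=\gamma_0e_{41}^2\gamma_0^{-1}=0$. Hence $X$ contains the line
\[
t\longmapsto\bigl(\ell(t),\,(t^q-t)A\bigr),\qquad\text{where }\ell(t)=[\gamma](I+\tau tA).
\]
For $a\in\F_q$ we have $\ell(a)=[\gamma U_4(a)]$, and right multiplication of $\gamma$ by a constant matrix does not change $[\gamma]$. Assign to each right vertex $(\gamma',j)$ the point $[\gamma']$. Then the neighbor of $\ell$ with index $j$ is assigned the point $\ell(a_j)$.

Induction on word length now shows that every point $([\gamma],0)$ lies in $X^\circ$. The pair $([\gamma],\gamma_0)$ determines $\gamma$ up to $q^r$ choices, because $\tau^{m+1}\Mat(\F_q\{\tau\})\subseteq\tau^m\cA$. So the rank $D$ in Fact~\ref{fact:etale} satisfies
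\begin{equation}\label{eq:rank}
D\ge q^{-2r}|\Gamma_m|.
\end{equation}

The next lemma is the source of the square root.

\begin{lemma}[Expansion around a line]\label{lem:series}
Let $A\in\Mat(\F_q)$ satisfy $\bar AA=0$. For $N=(t^q-t)A+W$, the system \eqref{eq:X} has a solution $y$ with entries in $\K[t][[W]]$, equal to $I+\tau tA$ at $W=0$. Every monomial of degree $n$ in $W$ that occurs in $y$ has degree at most $4pn+1$ in $t$.
\end{lemma}

\begin{proof}
If $P$ vanishes at $W=0$, then $\Sigma(P)=\sum_{l\ge0}P^{(q^l)}$ solves $z^{(q)}-z=P$. Put $z=\Sigma(W)$ and $y_1=tA+z$. Call a series \emph{light} if each of its monomials of degree $n$ in $W$ has degree at most $4pn-2p$ in $t$. Light series vanish at $W=0$, and $\Sigma$ preserves lightness. Since $\bar AA=0$,
\[
\bar y_1N=t^p\bar AW+(t^q-t)\bar zA+\bar zW.
\]
This is light, because $\bar z$ has order $p$. If $y_{l-1}$ is light, then the monomials of degree $n$ in $\bar y_{l-1}N$ have $t$-degree at most $4pn-2q+q\le4pn-2p$. So $y_l=\Sigma(\bar y_{l-1}N)$ is defined and light for all $l\ge2$.
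\end{proof}

Let $f$ be a polynomial in $x$ and $N$ that is nonzero on $X^\circ$. For $\ell$ and $A$ as above, define
\[
f^\ell(t,W)=f\bigl([\gamma]y,\ (t^q-t)A+W\bigr)\in\K[t][[W]],\qquad\nu(\ell)=\ord f^\ell.
\]
Two power series solutions of \eqref{eq:X} with the same $N$ and the same constant term agree. Indeed, their first difference would satisfy $z^{(q)}=z$ and have constant term zero. Therefore, for $a\in\F_q$,
\begin{equation}\label{eq:compat}
f^\ell(a+\sigma,W)=f^{\ell(a)}\bigl((\sigma^q-\sigma)A+W\bigr)\quad\text{in }\K[[\sigma,W]].
\end{equation}
In particular $f^\ell(a,W)=f^{\ell(a)}(W)$, and $\nu(\ell)$ is finite.

\begin{lemma}\label{lem:line}
For every $a\in\F_q$, the series $f^{\ell(a)}$ is $(\K A,1,\nu(\ell))$-flat, and so has order at least $\nu(\ell)$. Moreover,
\[
\sum_{a\in\F_q}\bigl(\ord f^{\ell(a)}-\nu(\ell)\bigr)\le\deg_tf^\ell_{\nu(\ell)}.
\]
\end{lemma}

\begin{proof}
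The substitution $\lambda=\sigma^q-\sigma$ is an invertible change of formal variable. By \eqref{eq:compat}, $f^{\ell(a)}(W+\lambda A)$ has order $\nu(\ell)$ in $W$. Its part of total degree $n$ thus has degree at most $n-\nu(\ell)$ in $\lambda$, which is the first claim. Equation \eqref{eq:compat} also shows that $f^\ell_{\nu(\ell)}$ vanishes to order at least $\ord f^{\ell(a)}-\nu(\ell)$ at $t=a$. Counting roots gives the second claim.
\end{proof}

\subsection{The auxiliary function}

Call a set of vertices \emph{small} if it has at most $q^{-3r}|\Gamma_m|$ elements.

\begin{lemma}\label{lem:aux}
For every nonempty small set $S$ of left vertices there is a polynomial $f$, nonzero on $X^\circ$, such that every $\ell\in S$ satisfies $\nu(\ell)>0$ and
\begin{equation}\label{eq:tdeg}
\deg_tf_n^\ell\le5pn\quad\text{for all }n.
\end{equation}
\end{lemma}

\begin{proof}
Choose monomials $\psi_1,\dots,\psi_D$ in the entries of $x$ that are linearly independent over $\K[N]$ on $X^\circ$. Let $M\ge1$ be at least all their degrees. The polynomials $f=\sum_l\psi_lP_l(N)$ with $\deg P_l\le M$ give a space of functions on $X^\circ$ of dimension
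\[
D\binom{M+r}{r}\ge q^r|S|\binom{M+r}{r},
\]
by \eqref{eq:rank}. Require $\ord f^{\ell(a)}\ge8pM$ for all $\ell\in S$ and $a\in\F_q$. The number of linear conditions is at most
\[
q|S|\binom{8pM+r}{r}\le q(8p)^r|S|\binom{M+r}{r}.
\]
Since $q(8p)^r<q^r$, there is a nonzero solution $f$.

Lemma~\ref{lem:series} gives $\deg_tf_n^\ell\le4pn+M+qM\le4pn+2qM$. For $\ell\in S$, Lemma~\ref{lem:line} then gives $q(8pM-\nu(\ell))\le4p\nu(\ell)+2qM$. Hence $\nu(\ell)\ge2pM$. So every nonzero $f_n^\ell$ has $2qM\le pn$, and \eqref{eq:tdeg} follows.
\end{proof}

\subsection{Propagating flatness}

Fix $S$ and $f$ as in Lemma~\ref{lem:aux}.

\begin{lemma}[Interpolation]\label{lem:interp}
Let $\ell\in S$, and let $\kappa$ be a power of $2$. Suppose that $\Delta$ pairs $(a,B_a)$ force $E$, and that $f^{\ell(a)}$ is $(B_a,\kappa,\mu)$-flat for each of them. Then $f^\ell$ is $(E,\,2\Lambda\kappa,\,\mu/(1+\delta))$-flat.
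\end{lemma}

\begin{proof}
Fix $n$ with $f_n^\ell\ne0$, and put $\rho=\deg_Ef_n^\ell$. Call the $\Delta$ elements $a^{1/\kappa}$ \emph{nodes}. Choose $N_0\in E$ and a non-node $\xi_0\in\K$ such that $f_n^\ell(\xi_0^\kappa,W+\lambda N_0)$ has degree $\rho$ in $\lambda$.

We first find a matrix polynomial $w(\xi)$ of degree less than $\Delta-k$ with $w(\xi_0)=N_0$ and $w(a^{1/\kappa})\in B_a$ for all $a$. Suppose there is none. By linear duality there are functionals $\varphi_z$, indexed by $\xi_0$ and the nodes, such that $\varphi_{a^{1/\kappa}}$ vanishes on $B_a$, $\varphi_{\xi_0}(N_0)\ne0$, and $\sum_z\varphi_z(w(z))=0$ for all $w$ of degree less than $\Delta-k$. The dual of a Reed--Solomon code of length $\Delta+1$ and dimension $\Delta-k$ is a rescaled Reed--Solomon code of dimension $k+1$. So there is one polynomial $F$ of degree at most $k$ such that each $\varphi_z$ is $F(z)$ times a nonzero scalar. This contradicts forcing.

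Let $G(\xi)$ be the coefficient of $\lambda^\rho$ in $f_n^\ell(\xi^\kappa,W+\lambda w(\xi))$. It is a polynomial over $\K[W]$, and $G(\xi_0)\ne0$. By \eqref{eq:tdeg},
\[
\deg G\le5pn\kappa+\rho(\Delta-k).
\]

We claim that $G$ vanishes to order at least $\rho-\kappa(n-\mu)$ at each node $\alpha=a^{1/\kappa}$. Write $\xi=\alpha+\zeta$, so that $\xi^\kappa=a+\zeta^\kappa$. By \eqref{eq:compat},
\[
f_n^\ell(a+\zeta^\kappa,W)=\sum_{n'\ge n}(\zeta^{\kappa q}-\zeta^\kappa)^{n'-n}P_{n'}(W),
\]
where $P_{n'}$ is the coefficient of $\sigma^{n'-n}$ in $f_{n'}^{\ell(a)}(W+\sigma A)$. Each nonzero $P_{n'}$ has $\deg_{B_a}P_{n'}\le\kappa(n'-\mu)$. Now $w(\xi)=w(\alpha)+\zeta w_1(\zeta)$ for a polynomial $w_1$, and $w(\alpha)\in B_a$. So in $P_{n'}(W+\lambda w(\xi))$, at most $\kappa(n'-\mu)$ factors of $\lambda$ in any term come without a factor of $\zeta$. The contribution of $n'$ to $G$ therefore has order in $\zeta$ at least
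\[
\kappa(n'-n)+\rho-\kappa(n'-\mu)=\rho-\kappa(n-\mu).
\]
This proves the claim.

Counting roots gives $\Delta(\rho-\kappa(n-\mu))\le5pn\kappa+\rho(\Delta-k)$. Since $\Delta=\Lambda k$ and $5p=\delta\Delta$, this says
\[
\rho\le\Lambda\kappa(1+\delta)\Bigl(n-\frac{\mu}{1+\delta}\Bigr).
\]
The lemma follows because $\rho\ge0$ and $\delta\le1$.
\end{proof}

Say that $\ell=(\gamma,i)\in S$ is \emph{$(s,\kappa,\mu)$-flat} if $f^\ell$ is $(\gamma_0*E_s,\kappa,\mu)$-flat. Call two left vertices with indices $i,i'$ \emph{transverse} if $b_i\ne b_{i'}$ and $b_i'\ne b_{i'}'$.

\begin{corollary}\label{cor:step}
Assume \textup{(G1)}. Let $s\in\{1,2,3\}$, and let $\kappa$ be a power of $2$. Suppose that $\ell\in S$ has $\Delta$ neighbors with distinct $a_j$, each adjacent to an $(s,\kappa,\mu)$-flat vertex of $S$ transverse to $\ell$. Then $\ell$ is $(s+1,\,2\Lambda\kappa,\,\mu/(1+\delta))$-flat.
\end{corollary}

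\begin{proof}
Let $\ell'=(\gamma',i')$ be the flat vertex that shares the neighbor with index $j$. The series $f^{\ell(a_j)}(W)=f^{\ell'}(a_j,W)$ is $(\gamma_0'*E_s,\kappa,\mu)$-flat. By \eqref{eq:transition} and (G1), the pairs $(a_j,\gamma_0'*E_s)$ force $\gamma_0*E_{s+1}$. Apply Lemma~\ref{lem:interp}.
\end{proof}

\begin{lemma}\label{lem:end}
No $\ell\in S$ is $(4,\kappa,\mu)$-flat with $\kappa\le2^8(2\Lambda)^4$ and $\mu\ge(1+\delta)^{-8}\nu(\ell)$.
\end{lemma}

\begin{proof}
Put $n=\nu(\ell)>0$. Since $E_4$ is the whole space, $\deg_{E_4}f_n^\ell=n$. Flatness would give $n\le\kappa(n-\mu)\le8\delta\kappa n$. But $8\delta\kappa\le5\cdot2^{15}\Lambda^3p/k=5/8$.
\end{proof}

\section{Unique-neighbor expanders with square-root loss}\label{sec:vertex}

\begin{theorem}[Formal version of Theorem~\ref{thm:main}]\label{thm:vertex}
Take a good labeling in the vertex setting. Every small set $S$ on the side of $Z_m$ of degree $d_i$ has at least $(d_i-4\Delta)|S|$ neighbors, and at least $(d_i-8\Delta)|S|$ unique-neighbors.
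\end{theorem}

To obtain Theorem~\ref{thm:main}, let $p$ be the least power of $2$ with $p\ge\max(16,p_0,\sqrt{d_2})$. Then $\Delta=O(\sqrt{d_2})$ and $q=O(d_2)$, while $|V(Z_m)|\le2d_2|\Gamma_m|$. Lemma~\ref{lem:size} gives the girth.

\begin{proof}
By transposing, it suffices to treat left sets. Call a neighbor of $\ell\in S$ \emph{shared} if it has another neighbor in $S$. We show that every nonempty small $S$ has a vertex with fewer than $4\Delta$ shared neighbors. Removing this vertex and inducting gives $|N(S)|\ge(d_1-4\Delta)|S|$. The number of unique-neighbors is at least $2|N(S)|-d_1|S|$, so the theorem follows.

Suppose instead that every vertex of $S$ has at least $4\Delta$ shared neighbors. Apply Section~\ref{sec:mult} to the labeling and to its rotation. This gives two \emph{models} of $Z_m$, each with its own auxiliary function for $S$. Let $\nu_1,\nu_2:S\to\mathbb{Z}_{>0}$ be the two vanishing orders.

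\paragraph{Choosing a region of nearly constant order.}
Fix $\ell\in S$. By (G2), its neighbors have distinct parameters on its line in each model. By Lemma~\ref{lem:line} and \eqref{eq:tdeg}, in model $v$ at most $5p/\delta=\Delta$ neighbors have a point of order greater than $(1+\delta)\nu_v(\ell)$. Choose $2\Delta$ shared neighbors for which this happens in neither model. At each of them choose another adjacent vertex $\ell'\in S$, and call it a \emph{child} of $\ell$. By (G2), $\ell'$ is transverse to $\ell$. The order along $\ell'$ is at most the order at any of its points, so
\[
\nu_v(\ell')\le(1+\delta)\nu_v(\ell)\qquad(v=1,2).
\]
Let $\ell_0$ minimize $\nu_1\nu_2$ on $S$. A vertex $\ell$ reached from $\ell_0$ in at most four child steps has $\nu_v(\ell)\le(1+\delta)^4\nu_v(\ell_0)$ for both $v$. By minimality of the product,
\[
\nu_v(\ell)\ge\mu_v:=(1+\delta)^{-4}\nu_v(\ell_0)\qquad(v=1,2).
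\]

\paragraph{Four rounds of interpolation.}
We claim that, for $s=1,2,3,4$, every vertex reached from $\ell_0$ in $4-s$ steps is $(s,\,(2\Lambda)^s,\,(1+\delta)^{-s}\mu_v)$-flat in at least one model $v$.

For $s=1$, take $\Delta$ children of the vertex $\ell=(\gamma,i)$. In each model $v$, Lemma~\ref{lem:line} shows that the series at the point shared with a child of direction $A'$ is $(\K A',1,\mu_v)$-flat. By \eqref{eq:transition} and (G3), these directions force $\gamma_0*E_1$ in at least one model. Lemma~\ref{lem:interp} gives the claim.

For the step from $s$ to $s+1$, at least $\Delta$ of the $2\Delta$ children satisfy the claim in the same model. Apply Corollary~\ref{cor:step} in that model.

For $s=4$, the claim about $\ell_0$ contradicts Lemma~\ref{lem:end}.
\end{proof}

\section{Density of small subgraphs}\label{sec:edge}

\begin{theorem}[Formal version of Theorem~\ref{thm:main2}]\label{thm:edge}
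Take a good labeling in the edge setting. Every small set $S_0\subseteq V(Z_m)$ spans at most $\Delta'|S_0|$ edges.
\end{theorem}

To obtain Theorem~\ref{thm:main2}, let $p$ be the least power of $2$ with $p\ge\max(16,p_0,d^{1/3})$. Then $\Delta'=O(\Lambda^8p)=O(d^{1/3}\log^8d)$.

\begin{proof}
Otherwise $S_0$ contains a nonempty subgraph of minimum degree at least $\Delta'$. After transposing if necessary, its left side is at least as large as its right side. By (G5), each left vertex has $3\Delta$ edges in this subgraph with distinct $a_j$, or $3\Delta$ with distinct $c_j$. After rotating if necessary, at least half of the left vertices are of the first kind. Keep these left vertices, $3\Delta$ such edges at each, and all the right vertices. There are now at least $\Delta$ times as many edges as vertices. So we may pass to a nonempty subgraph $G$ of minimum degree at least $\Delta$, in which the edges at each left vertex have distinct $a_j$.

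Let $S$ be the left side of $G$. Take $f$ from Lemma~\ref{lem:aux}, and put $\mu=\min_{\ell\in S}\nu(\ell)$.

Consider a right vertex $(\gamma',j)$ of $G$. A neighbor $(\gamma,i)$ has direction $\gamma_0'*(U(\beta_i)*Y(h_{ij})e_{41})$. By (G4), the directions of the neighbors in $G$ span $\gamma_0'*Q_{41}$, which has dimension $144\le2^8$. This has two consequences.

First, $f^{[\gamma']}$ is $(\gamma_0'*Q_{41},2^8,\mu)$-flat, by Lemma~\ref{lem:line} and \eqref{eq:subadd}. For each neighbor $(\gamma,i)$, this subspace contains $\gamma_0*E_1=\gamma_0'*(U(\beta_i)*E_1)$. Since $\Delta>k$, any $\Delta$ pairs $(a,\gamma_0*E_1)$ force $\gamma_0*E_1$. So Lemma~\ref{lem:interp} shows that every $\ell\in S$ is $(1,\,2^8\cdot2\Lambda,\,\mu/(1+\delta))$-flat.

Second, each neighbor $(\gamma,i)$ of $(\gamma',j)$ is transverse to another neighbor in $G$. Indeed, by \eqref{eq:quadrant} there is a nonzero functional on $Q_{41}$ that sends $U(b,b')*Ye_{41}$ to $(b+b_i)(\bar b'+\bar b_i')Y_{11}$. It cannot vanish on a spanning set.

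We may therefore apply Corollary~\ref{cor:step} three times to all of $S$. Every $\ell\in S$ is then $(4,\,2^8(2\Lambda)^4,\,(1+\delta)^{-4}\mu)$-flat. For $\ell$ with $\nu(\ell)=\mu$, this contradicts Lemma~\ref{lem:end}.
\end{proof}

\appendix
\section{Random labelings are good}\label{app:random}

We prove Lemma~\ref{lem:good}. Choose the $h_{ij}$ independently and uniformly from $H$. Independently, choose the four lists $(a_j),(c_j),(b_i),(b_i')$. In the vertex setting each is a uniform list of distinct elements of $\F_q$. In the edge setting each is a uniform list, with repetition allowed. The rotation and the transpose are distributed in the same way. So it suffices to show that each property holds with probability $1-o(1)$ as $p\to\infty$, uniformly in the degrees.

All functionals below are defined over $\F_q$, and all implied constants are absolute. A uniform $6\times6$ matrix over $\F_q$ is invertible with probability at least $1/2$. Hence a nonzero functional vanishes on a uniform element of $\GL_6(\F_q)$ with probability at most $2/q$.

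\subsection{Two probability estimates}

\begin{lemma}\label{lem:corner}
Let $\varphi$ be a functional that is nonzero on the quadrant $Q_{uv}$, and let $h\in H$ be uniform. With probability $1-O(1/q)$, the functional $\varphi$ is nonzero on $hU(\beta)*V_{uv}$ for every $\beta\in(\F_q^\times)^2$.
\end{lemma}

\begin{proof}
Fix $\beta=(b,b')$. We have $hU(\beta)h^{-1}=I+M_1e_{12}+M_3e_{34}$, where $M_1=bh_1h_2^{-1}$ and $M_3=b'h_3h_4^{-1}$ are independent and uniform in $\GL_6(\F_q)$. Since $h*V_{uv}=V_{uv}$, the subspace in question consists of the elements
\[
\begin{pmatrix}\bar M_{u-1}\\ I\end{pmatrix}Y\begin{pmatrix}I&M_v\end{pmatrix}
\]
of $Q_{uv}$. On $Q_{uv}$ write $\varphi(N)=\operatorname{tr}(\Phi N)$, where $\Phi$ is a nonzero $12\times12$ matrix. Then $\varphi$ vanishes on the subspace exactly when $(P,P')=(M_v,\bar M_{u-1})$ solves
\begin{equation}\label{eq:bilinear}
\begin{pmatrix}I&P\end{pmatrix}\Phi\begin{pmatrix}P'\\ I\end{pmatrix}=0.
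\end{equation}
Over $\K$, the solutions of \eqref{eq:bilinear} have codimension at least $6$. Indeed, a nonzero row of $\Phi$ shows that the $P'$ with $\Phi\binom{P'}{I}=0$ have codimension at least $6$. For any other $P'$, a nonzero column of $\Phi\binom{P'}{I}$ shows the same for the admissible $P$.

Write $(M_1,M_3)$ in $144$ coordinates over $\F_p$. The pair $(M_v,\bar M_{u-1})$ is given by linear forms in these coordinates that are independent over $\K$. This holds even when $v=u-1$, since $z+\omega z'$ and $z+\bar\omega z'$ are independent for $\omega\in\F_q\setminus\F_p$. So the bad coordinates lie on an algebraic set of dimension at most $138$, defined by $36$ equations of degree at most $2$. By B\'ezout's inequality \cite{Hei83}, the degrees of its components sum to at most $2^{36}$. An irreducible affine variety of dimension $n$ and degree $g$ has at most $gp^n$ points with coordinates in $\F_p$, as one sees by slicing along a nonconstant coordinate and inducting. The failure probability for this $\beta$ is therefore at most $4\cdot2^{36}p^{-6}=O(q^{-3})$. Take a union bound over $\beta$.
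\end{proof}

\begin{lemma}\label{lem:tail}
Consider at most $d=\max(d_1,d_2)$ events. Suppose that any $\Delta/4$ of them hold together with probability at most $(C_1/q)^{\Delta/4}$, for an absolute constant $C_1$. For large $p$, the probability that at least $\Delta/4$ of them hold is at most $q^{-2^{14}k}$.
\end{lemma}

\begin{proof}
The probability is at most $z^{\Delta/4}$, where $z=4eC_1d/(q\Delta)$. In the vertex setting, $z=O(1/p)\le q^{-1/4}$ and $\Delta=2^{18}k$. In the edge setting, $z=O(1/\log q)\le1/2$ and $\Delta\ge2^{18}k\log q$.
\end{proof}

Below we take union bounds over one or two polynomials $F$ of degree at most $k$, one or two automorphisms $a\mapsto a^{1/\kappa}$ of $\F_q$, an index $i$ or $j$, and a level $s$. There are at most $q^{2r(k+1)+5}\le q^{2^{12}k}$ choices. So the estimate in Lemma~\ref{lem:tail} suffices for each of them.

\subsection{Proof of Lemma~\ref{lem:good}}

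\paragraph{Property (G1).}
Fix $i$, $s$, $\kappa$, and a polynomial $F$ whose coefficients do not all vanish on $E_{s+1}$. Put $\alpha_j=a_j^{1/\kappa}$ and
\[
\varphi_j(N)=F(\alpha_j)\bigl(U_2(c_j)*N\bigr).
\]
Call $j$ \emph{degenerate} if $\varphi_j$ vanishes on every quadrant whose corner lies in $E_s$. We claim that, outside an event of probability at most $q^{-2^{14}k}$, the degenerate $j$ have at most $k+\Delta/4$ distinct values $a_j$.

If $s=3$, all four corners lie in $E_s$. Degeneracy then means $F(\alpha_j)=0$, which allows at most $k$ values.

If $s\le2$, choose a matrix $N_1$ in one of the corners in $E_{s+1}$ such that $P(\xi)=F(\xi)(N_1)$ is a nonzero polynomial. If $N_1\in V_{41}$, then $\varphi_j(N_1)=P(\alpha_j)$, which again allows at most $k$ values. Otherwise $N_1$ is $Ye_{43}$, $Ye_{21}$ or $Ye_{23}$, where the last case needs $s=2$. Let $N_0$ be $Ye_{42}$, $Ye_{31}$ or $Ye_{33}$, respectively. Then $N_0$ lies in a quadrant whose corner is in $E_s$. Also $U_2(c)*N_0$ equals $N_0+cN_1$ in the first case, and $N_0+\bar cN_1$ in the other two. So for a degenerate $j$, either $P(\alpha_j)=0$, or $c_j$ takes one value determined by $a_j$. Given the list $(a_j)$, any $n$ entries of $(c_j)$ take prescribed values with probability at most $(e/q)^n$, in either setting. Lemma~\ref{lem:tail} proves the claim.

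Now condition on the four lists. Call a nondegenerate $j$ \emph{bad} if $F(\alpha_j)$ vanishes on $T_{ij}(\beta)*E_s$ for some $\beta\in(\F_q^\times)^2$. By Lemma~\ref{lem:corner}, this has probability $O(1/q)$. It depends only on $h_{ij}$, so these events are independent. By Lemma~\ref{lem:tail} and the union bound, with probability $1-o(1)$ every choice of $(i,s,\kappa,F)$ satisfies the claim and has fewer than $\Delta/4$ bad indices. Since $k+\Delta/2<\Delta$, every set $J$ as in (G1) then contains an index that is neither degenerate nor bad. This proves (G1).

\paragraph{Properties (G2) and (G3).}
Property (G2) holds by construction. If (G3) fails for $i$, there are witnesses $(\kappa,F)$ for the labeling and $(\kappa',F')$ for its rotation, and neither polynomial vanishes identically on $V_{41}$. Fix these witnesses and condition on the four lists. Discard the at most $2k$ indices $j$ for which $F(a_j^{1/\kappa})$ or $F'(c_j^{1/\kappa'})$ vanishes on $V_{41}$.

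For a remaining $j$ and any $i'\ne i$, consider the functional
\[
Y\longmapsto F(a_j^{1/\kappa})\bigl(T_{ij}(\beta_i+\beta_{i'})*Ye_{41}\bigr),
\]
and its counterpart for the rotation. Recall that $U_2(c)$ acts trivially on $V_{41}$. By (G2) and Lemma~\ref{lem:corner}, with probability $1-O(1/q)$ over $h_{ij}$, both functionals are nonzero for every $i'\neq i$.

Call $j$ \emph{bad} if, for some $i'\neq i$, the first functional vanishes at $Y(h_{i'j})$ and the second vanishes at $Y(\theta^2(h_{i'j}))$. For uniform $h$, the matrices
\[
Y(h)=\bar h_4^{-1}h_1\qquad\text{and}\qquad Y(\theta^2(h))=h_2^{-1}h_3
\]
are independent and uniform in $\GL_6(\F_q)$. So $j$ is bad with probability at most $O(1/q)+d(2/q)^2=O(1/q)$. Different $j$ involve disjoint sets of the elements $h_{i'j}$, so these events are independent. A failure of (G3) needs at least $\Delta-2k\ge\Delta/4$ bad indices. Lemma~\ref{lem:tail} and the union bound exclude this.

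\paragraph{Property (G4).}
Fix $j$ and a nonzero functional $\varphi$ on $Q_{41}$. By \eqref{eq:quadrant}, the map $Y\mapsto\varphi(U(\beta_i)*Ye_{41})$ depends on $(b_i,\bar b_i')$ as a nonzero polynomial of degree at most $2$. So it is the zero functional with probability at most $2/q$. Hence $\varphi$ vanishes on $U(\beta_i)*Y(h_{ij})e_{41}$ with probability at most $4/q$, independently for different $i$. Apply Lemma~\ref{lem:tail} and a union bound over $j$ and $\varphi$.

\paragraph{Property (G5).}
A failure gives a product of two sets of size at most $3\Delta$ that contains $(a_j,c_j)$ for $\Delta'$ indices $j$. Since $d\le p^3$, the probability of this is at most
\[
q^{6\Delta}\Bigl(\frac{ed}{\Delta'}\cdot\frac{9\Delta^2}{q^2}\Bigr)^{\Delta'}\le q^{6\Delta}\,2^{-\Delta'}.
\]
This is $o(1)$, because $\Delta'\ge54\Delta\log q$. \qed

\end{document}
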